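\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Many primes and a prescribed almost-prime]{Bounded length intervals containing many primes and a prescribed almost-prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Maynard--Tao theorem gives $m$ primes in infinitely many translates of any admissible set of $e^{Cm}$ integers, but does not say which entries they are. We show, unconditionally, that any one entry can be chosen in advance and required to have at most two prime factors, however large $m$ is. At the same time any $\ell$ further entries can be required to have $O(\log 2\ell)$ prime factors each. We also prove an analogue for Goldbach's problem.
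\end{abstract}
\maketitle

\section{Introduction}
We would like to know how close to prime several nearby integers can be at once. A finite set of integers is \textit{admissible} if it misses a residue class modulo every prime. The expected answer is the following.

\begin{cnjctr}[Prime tuples conjecture]
If $\{h_0,\dots,h_k\}$ is admissible, then $n+h_0,\dots,n+h_k$ are all prime for infinitely many $n$.
\end{cnjctr}

There are two main approximations to this conjecture. Chen's theorem \cite{Chen} keeps the positions and weakens primality: there are infinitely many primes $p$ such that $p+2$ has at most two prime factors. Heath-Brown and Li \cite{HBL} showed that one can also bound the number of prime factors of $p+6$. These results produce only one prime.

The method of Goldston, Pintz and Y\i ld\i r\i m \cite{GPY} keeps primality and gives up the positions. It led to Zhang's theorem on bounded gaps \cite{Zhang}, and to the theorem of Maynard \cite{Maynard3} and Tao that $m$ of the entries are prime infinitely often once $k\ge e^{Cm}$. Polymath \cite{Polymath} obtained $\liminf(p_{n+1}-p_n)\le 246$ and Stadlmann \cite{Stadlmann} obtained $240$. See \cite{Lewulis} for more recent claims and for larger clusters.

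Before Zhang's work, Maynard \cite{Maynard1} looked for primes and almost-primes together. Assuming that the primes have level of distribution $\theta\in(1/2,0.99)$, he found two primes in a long admissible tuple while $\ell$ prescribed entries have at most $240\ell^2/(2\theta-1)^3$ prime factors. Under much stronger hypotheses he found two primes and a number with at most four prime factors in intervals of length $90$. Unconditional versions followed from Zhang's theorem \cite{Pintz,Maynard2}, the second of these with $31$ prime factors.

When the almost-primes may lie anywhere in the tuple, such statements are now contained qualitatively in the Maynard--Tao theorem. When their positions are prescribed they are not. In a related direction, Li and Pan \cite{LiPan} and B.~Chen \cite{BChen} found bounded intervals containing $m$ primes $p$ for which each $p+2$ has $O(m)$ prime factors.

We show that a prescribed entry can be given Chen's bound of two prime factors in the presence of any number of primes. The scope of this is limited. It does not shorten the known gaps between primes, and it does not break the parity barrier. Its two main ingredients, Chen's switching argument and the Maynard--Tao weights, are known. What we add is that they can be run together with a loss which does not depend on the length of the tuple.

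\section{Initial Estimates}
We need no unproved hypothesis, only the following standard results. Given a finite set $\mathcal{P}$ of primes, \textit{sieve weights of level $D$} are numbers $\lambda_d^\pm\in[-1,1]$, supported on squarefree $d\le D$ composed of primes in $\mathcal{P}$, such that for every integer $u$
\[
\sum_{d|u}\lambda_d^-\le \mathbf{1}(u\text{ has no prime factor in }\mathcal{P})\le\sum_{d|u}\lambda_d^+ .
\]

\begin{lmm}[Fundamental lemma, {\cite[Lemma 6.8]{FI}}]\label{lmm:FL}
Let $\mathcal{P}\subset[2,z)$ and $s\ge 9\kappa+1$. There are sieve weights of level $z^s$ with the following property. If $g$ is multiplicative, $0\le g(p)<1$, and
\[
\prod_{p\in\mathcal{P},\ w\le p<w'}(1-g(p))^{-1}\le K\Bigl(\frac{\log w'}{\log w}\Bigr)^{\kappa}\qquad(2\le w<w'),
\]
then $\sum_d\lambda_d^\pm g(d)$ equals $\prod_{p\in\mathcal{P}}(1-g(p))$ with relative error at most $e^{9\kappa-s}K^{10}$.
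\end{lmm}

\begin{lmm}[Linear sieve, {\cite[Chapter 12]{FI}}]\label{lmm:LS}
Let $\mathcal{P}\subset[2,z)$ and $V_{\mathcal{P}}=\prod_{p\in\mathcal{P}}(1-1/p)$. There are sieve weights $\sigma^\pm_d$ of level $z^s$ such that, uniformly as $z\to\infty$,
\begin{align*}
0\le \sum_d\frac{\sigma_d^+}{d}&\le\Bigl(\frac{2e^\gamma}{s}+o(1)\Bigr)V_{\mathcal{P}}&&(1\le s\le 3),\\
\sum_d\frac{\sigma_d^-}{d}&\ge\Bigl(\frac{2e^\gamma\log(s-1)}{s}-o(1)\Bigr)V_{\mathcal{P}}&&(2\le s\le 4).
\end{align*}
\end{lmm}

Let $N$ be large, and put $z=N^{1/8}$ and $y=(3N)^{1/3}$. Let $\chi_1$ be the indicator function of the primes, and let $\beta$ be that of the integers $p_1p_2p_3$ with $z\le p_1<y\le p_2<p_3$. For $\alpha\in\{\chi_1,\beta\}$ the prime number theorem gives
\begin{equation}\label{eq:Mean}
\sum_{N<u\le 2N}\alpha(u)\sim\frac{c_\alpha N}{\log N},\qquad c_{\chi_1}=1,\qquad c_\beta=\int_{1/8}^{1/3}\frac{\log(2-3t)}{t(1-t)}dt<0.364 .
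\end{equation}
The integral is the one in the usual proof of Chen's theorem \cite[Chapter 10]{Nathanson}.

\begin{lmm}[Bombieri--Vinogradov, and its extension to convolutions \cite{Motohashi}]\label{lmm:BV}
For $\alpha\in\{\chi_1,\beta\}$ and fixed $A,B,\eta>0$,
\[
\sum_{q\le N^{1/2-\eta}}\mu^2(q)B^{\omega(q)}\max_{(a,q)=1}\Biggl|\sum_{\substack{N<u\le 2N\\ u\equiv a\ (q)}}\alpha(u)-\frac{1}{\phi(q)}\sum_{N<u\le 2N}\alpha(u)\Biggr|\ll\frac{N}{(\log N)^A}.
\]
\end{lmm}

The usual main term for $\beta$ has the condition $(u,q)=1$. Dropping it changes the inner sum by $O(N/z)$, which is negligible.

\begin{lmm}[Maynard, {\cite[Proposition 4.3]{Maynard3}}]\label{lmm:Mk}
For all large $k$ there is a continuous $F:[0,\infty)^k\to\mathbb{R}$, supported on $t_1+\dots+t_k\le 1$, such that $\sum_{i=1}^kJ_i\ge\frac12I\log k>0$, where
\[
I=\int F^2\,dt_1\cdots dt_k,\qquad J_i=\int\Bigl(\int F\,dt_i\Bigr)^2\prod_{j\ne i}dt_j.
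\]
\end{lmm}

Maynard obtains the ratio $\log k-2\log\log k-2$. We may take $F$ continuous because $I$ and $J_i$ are continuous on $L^2$ of the simplex.

\section{Statement of Results}
Prime factors are counted with multiplicity.

\begin{thrm}\label{thrm:Main}
There is an absolute constant $C$ with the following property. Let $m\ge1$, $\ell\ge 0$ and $k\ge e^{Cm}$, and let $h_0,\dots,h_{k+\ell}$ be distinct integers, in any order, forming an admissible set. Then for all large $N$ there are $\gg N/(\log N)^{k+\ell+1}$ integers $n\in(N,2N]$ such that
\begin{enumerate}
\item $n+h_0$ has at most two prime factors;
\item at least $m$ of $n+h_1,\dots,n+h_k$ are prime;
\item each of $n+h_{k+1},\dots,n+h_{k+\ell}$ has at most $C\log(2\ell)$ prime factors.
\end{enumerate}
\end{thrm}

The bounds in (1) and (3) do not depend on $m$, and the lower bound for $k$ does not depend on $\ell$. The order $\log\ell$ in (3) is the one Heath-Brown \cite{HB} obtained without asking for any primes.

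\begin{thrm}\label{thrm:Goldbach}
There is an absolute constant $C$ such that, for each $m\ge 1$, every sufficiently large integer is a sum $q+n$ of positive integers, where $q$ has at most two prime factors and $[n,n+e^{Cm}]$ contains at least $m$ primes.
\end{thrm}

\section{Proof of Theorem \ref{thrm:Main}}
We work in slightly greater generality, so as to cover Theorem \ref{thrm:Goldbach} too. Let $L_j(n)=\pm(n-b_j)$ for $0\le j\le k+\ell$, where the integers $b_j$ may depend on $N$. Let $\Pi=\prod_jL_j$, and let $\nu(d)$ be the number of roots of $\Pi$ modulo $d$. We assume the following.
\begin{enumerate}
\item[(a)] $\nu(p)<p$ for every prime $p$.
\item[(b)] $\Delta=\prod_{i<j}|b_i-b_j|$ satisfies $0<\Delta\le N^{O(1)}$.
\item[(c)] Each $L_j$ maps $(N,2N]$ onto an interval differing from $(N,2N]$ in $O(1)$ integers.
\end{enumerate}
These conditions hold for $L_j(n)=n+h_j$. We put
\[
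\theta=0.498,\qquad\eta=1/3000,\qquad R=N^\eta,\qquad z_0=N^\delta,\qquad\tau=\delta e^\gamma,
\]
so that $\theta+5\eta=1/2-\eta$. Here $\delta>0$ is fixed, and sufficiently small in terms of $k$, $\ell$ and the function $F$ of Lemma \ref{lmm:Mk}. Implied constants may depend on all of these and on the constants in (b) and (c). Sums over $n$ run over $(N,2N]$.

The plan is to remove the primes below $z_0$ from all the forms at once. Divisibility of different forms by the remaining primes is then essentially independent, so we can apply a different sieve to each group of forms.

Let $\cR$ be the set of squarefree integers with no prime factor below $z_0$. A \textit{divisor sum of level $D$}, where $D\le N$, is an expression
\[
G(n)=\sum_{e_0,\dots,e_{k+\ell}\in\cR}a_{\mathbf{e}}\prod_j\mathbf{1}(e_j|L_j(n)),
\]
where $a_{\mathbf{e}}=O(1)$, and $a_{\mathbf{e}}=0$ if the least common multiple of the $e_j$ exceeds $D$. It \textit{involves} $L_j$ if some non-zero term has $e_j>1$. A product of divisor sums is a divisor sum whose level is the product of the levels. Each $L_j(n)$ has $O(1)$ divisors in $\cR$, so $G(n)=O(1)$. We define
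\[
\E G=\sum_{\mathbf{e}}\frac{a_{\mathbf{e}}}{e_0\cdots e_{k+\ell}}=O(1).
\]
This is the expectation of $G$ when the conditions $p|L_j(n)$ are replaced by independent events of probability $1/p$. In particular $\E GG'=\E G\,\E G'$ if $G$ and $G'$ involve disjoint sets of forms, or disjoint sets of primes.

\subsection*{The weight on $L_1,\dots,L_k$}
For $r\in\cR$ let $\psi_r(u)=\prod_{p|r}(1/p-\mathbf{1}(p|u))$. We use the Maynard--Tao weight in its diagonal form:
\[
\Lambda(n)=\sum_{r_1,\dots,r_k\in\cR}F\Bigl(\frac{\log r_1}{\log R},\dots,\frac{\log r_k}{\log R}\Bigr)\prod_{j=1}^k\psi_{r_j}(L_j(n)).
\]
For $1\le i\le k$, let $\Lambda_i$ be the same expression with $\psi_{r_i}(L_i(n))$ replaced by $1/r_i$. Since $\sum_{r\in\cR,\,r\le R}1/r=O(1)$, both are divisor sums of level $R$. The sum $\Lambda_i$ involves neither $L_0$ nor $L_i$, and $\Lambda(n)=\Lambda_i(n)$ whenever $L_i(n)$ is prime. We put $X=\E\Lambda^2$ and $X_i=\E\Lambda_i^2$.

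\begin{lmm}\label{lmm:Ratio}
If $\delta$ is small enough and $N$ is large, then $X\gg1$ and
\[
\tau\sum_{i=1}^kX_i\ge\frac{\eta\log k}{3}X.
\]
\end{lmm}

\begin{proof}
In the independent model the $\psi_r$ are orthogonal, and $\E\psi_r^2=\phi(r)/r^2=(1+o(1))/r$. Let $\mu_N$ be the measure on $[0,1]$ with mass $\tau/(\eta r)$ at $\log r/\log R$ for each $r\in\cR$ with $r\le R$. Then
\begin{align*}
X&=(1+o(1))(\eta/\tau)^k\int F^2\prod_jd\mu_N(t_j),\\
X_i&=(1+o(1))(\eta/\tau)^{k+1}\int\Bigl(\int F\,d\mu_N(t_i)\Bigr)^2\prod_{j\ne i}d\mu_N(t_j).
\end{align*}
For fixed $t>\delta/\eta$, Buchstab's estimate for integers without small prime factors gives
\[
\mu_N([0,t])=\frac{\tau}{\eta}\Bigl(1+\int_1^{\eta t/\delta}\omega_B(u)\,du\Bigr)+o(1),
\]
where the Buchstab function $\omega_B(u)$ tends to $e^{-\gamma}$. Hence $\mu_N$ tends weakly to Lebesgue measure when we let $N\to\infty$ and then $\delta\to0$. The integrals above therefore tend to $I$ and $J_i$, and the result follows from Lemma \ref{lmm:Mk}.
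\end{proof}

\subsection*{The preliminary sieve}
Suppose first that $\ell\ge1$. Let $z_1=R^{1/(30\ell)}$, which we may assume exceeds $z_0$. Let $\Theta_0^\pm(n)$ be the upper and lower bounds from Lemma \ref{lmm:FL}, with $\kappa=\ell$ and $s=30\ell$, for the condition that $L_{k+1}(n)\cdots L_{k+\ell}(n)$ has no prime factor in $[z_0,z_1)$. By inclusion-exclusion they are divisor sums of level $R$.

We compute $\E\Theta_0^\pm$ by taking $g(p)=1-(1-1/p)^\ell$ in that lemma. For large $N$ we may take $K=2$. Thus $\E\Theta_0^\pm$ equals $\prod_{z_0\le p<z_1}(1-1/p)^\ell\gg1$ with relative error at most $2^{10}e^{-21}<10^{-6}$.

Let $v=\lceil10\log(30\ell)\rceil$. Let $\Psi(n)$ count the pairs $(j,e)$ such that $j>k$, $e|L_j(n)$, $e\le R$, and $e$ is a product of $v$ distinct primes, each at least $z_1$. By Mertens' theorem,
\[
\E\Psi\le\ell\,\frac{(\log(30\ell)+o(1))^v}{v!}\le\ell e^{-v}<10^{-6}.
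\]
We put $\Theta^+=\Theta_0^+$ and $\Theta^-=\Theta_0^--\Theta_0^+\Psi$. These are divisor sums of level $R^2$. They bound from above and below the indicator of the event that the sieve condition holds and $\Psi(n)=0$. Since $\Theta_0^+$ and $\Psi$ involve disjoint sets of primes,
\begin{equation}\label{eq:Theta}
(1-10^{-5})\,\E\Theta^+\le\E\Theta^-\le\E\Theta^+.
\end{equation}
If $\ell=0$ we simply take $\Theta^\pm=1$ and $\Psi=0$.

Let $\lambda^\pm(n)=\sum_{d|\Pi(n)}\lambda_d^\pm$, with weights of level $R$ from Lemma \ref{lmm:FL} for the primes below $z_0$ and $\kappa=k+\ell+1$. Let $\rho(n)$ be the indicator of the conditions that $\Pi(n)$ has no prime factor below $z_0$, that no $L_j(n)$ with $j>k$ has a prime factor below $z_1$, and that $\Psi(n)=0$.

If $a^-\le a\le a^+$ and $b^-\le b\le b^+$ with $a,b\ge0$, then
\begin{equation}\label{eq:Vector}
ab=a^+b-(a^+-a)b\ge a^+b^--(a^+-a^-)b^+ .
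\end{equation}
This is the vector sieve inequality of Br\"udern and Fouvry \cite{BF}. It gives $\rho^-\le\rho\le\rho^+$, where
\[
\rho^+=\lambda^+\Theta^+,\qquad\rho^-=\lambda^+\Theta^--(\lambda^+-\lambda^-)\Theta^+ .
\]
We put $V=\prod_{p<z_0}(1-\nu(p)/p)$ and
\[
\cN=NV\,\E\Theta^+\gg N/(\log N)^{k+\ell+1}.
\]

\begin{lmm}\label{lmm:Eval}
Let $\delta$ be small enough, and let $G$ be a divisor sum of level $N^{\theta+2\eta}$ involving only $L_0,\dots,L_k$. Then
\begin{equation}\label{eq:Eval1}
\sum_n\rho^+(n)G(n)=\xi\,\cN\,\E G+o(\cN).
\end{equation}
If also $0\le j\le k$, $G$ does not involve $L_j$, and $\alpha\in\{\chi_1,\beta\}$, then
\begin{equation}\label{eq:Eval2}
\sum_n\alpha(L_j(n))\rho^\pm(n)G(n)=\xi\,c_\alpha\tau\,\cN\,\E G+o(\cN).
\end{equation}
Here each $\xi$ denotes a number, not always the same, with $|\xi-1|\le10^{-4}$.
\end{lmm}

\begin{proof}
We prove \eqref{eq:Eval2}. Let $G'$ be $\Theta^+G$ or $\Theta^-G$. It has level $N^{\theta+4\eta}$ and does not involve $L_j$. We expand $\sum_n\alpha(L_j(n))\lambda^\pm(n)G'(n)$ as a sum over $d$ and $\mathbf{e}$. Call $\mathbf{e}$ \textit{good} if its entries are pairwise coprime and coprime to $\Delta$.

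If $n$ contributes to a term in which $\mathbf{e}$ is not good, then $\Pi(n)$ is divisible by one of the $O(1)$ primes $p\ge z_0$ dividing $\Delta$. Such terms therefore contribute
\[
\ll\sum_{p|\Delta,\ p\ge z_0}\ \sum_{d\le R}\mu^2(d)\nu(d)\Bigl(\frac{N}{dp}+1\Bigr)=o(\cN).
\]

Now let $\mathbf{e}$ be good, and put $e=\prod_ie_i$. The function $\alpha(L_j(n))$ vanishes unless $L_j(n)$ is coprime to $d$. Subject to this, the conditions $d|\Pi(n)$ and $e_i|L_i(n)$ say that $L_j(n)$ lies in one of $\prod_{p|d}(\nu(p)-1)$ reduced classes modulo $de$. We have $de\le N^{1/2-\eta}$, and each modulus arises from $O(1)$ pairs $(d,\mathbf{e})$. By (c) and the divisor bound, we may replace the range of $L_j(n)$ by $(N,2N]$ at a total cost $N^{o(1)}$. Lemma \ref{lmm:BV} then bounds the sum of the errors by $o(\cN)$.

The main term contains the factor $\sum_{\mathbf{e}\text{ good}}a_{\mathbf{e}}/\phi(e)$. All the primes involved are at least $z_0$, so this factor is $\E G'+O(1/z_0)$. Thus, with $g$ multiplicative and $g(p)=(\nu(p)-1)/(p-1)$,
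\[
\sum_n\alpha(L_j(n))\lambda^\pm(n)G'(n)=\Bigl(\sum_{N<u\le2N}\alpha(u)\Bigr)\Bigl(\sum_d\lambda_d^\pm g(d)\Bigr)\E G'+o(\cN).
\]
By (a), Lemma \ref{lmm:FL} applies with $K$ depending only on $k+\ell$, and with $s=\eta/\delta$. For small $\delta$ the sum over $d$ therefore equals, with relative error at most $10^{-6}$,
\[
\prod_{p<z_0}(1-g(p))=V\prod_{p<z_0}\Bigl(1-\frac1p\Bigr)^{-1}\sim V\tau\log N .
\]
Since $\E G'=\E\Theta^\pm\,\E G$, we obtain \eqref{eq:Eval2} from \eqref{eq:Mean} and \eqref{eq:Theta}.

The proof of \eqref{eq:Eval1} is the same, with $g(p)=\nu(p)/p$ and the trivial count of integers in a residue class in place of Lemma \ref{lmm:BV}.
\end{proof}

\subsection*{The main sum}
Let $\chi_2(u)$ be $1$ if $u$ has at most two prime factors and none below $z=N^{1/8}$, and $0$ otherwise. We consider
\begin{equation}\label{eq:S}
S=\sum_n\Bigl(\sum_{i=1}^k\chi_1(L_i(n))-(m-1)\Bigr)\chi_2(L_0(n))\rho(n)\Lambda(n)^2 .
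\end{equation}
Then $S=\sum_iQ_1(i)-(m-1)Q_2$, where
\begin{align*}
Q_1(i)&=\sum_n\chi_1(L_i(n))\chi_2(L_0(n))\rho(n)\Lambda_i(n)^2,\\
Q_2&=\sum_n\chi_2(L_0(n))\rho(n)\Lambda(n)^2.
\end{align*}

Let $\sigma(n)$ be the indicator of the condition that $L_0(n)$ has no prime factor in $[z_0,z)$. For these primes $V_{\mathcal{P}}\sim8\delta$. We apply Lemma \ref{lmm:LS} with $s=3$ for the upper bound and $s=8\theta$ for the lower bound. This gives divisor sums $\sigma^-\le\sigma\le\sigma^+$ of level $N^\theta$, involving only $L_0$, with
\begin{equation}\label{eq:Sigma}
0\le\E\sigma^+\le\frac{16\tau}{3}+o(1),\qquad\E\sigma^-\ge\frac{2\tau}{\theta}\log(8\theta-1)-o(1).
\end{equation}
Taking $G=\sigma^+\Lambda^2$ in \eqref{eq:Eval1}, we find that for large $N$
\begin{equation}\label{eq:Q2}
Q_2\le6\tau\cN X .
\end{equation}

We bound $Q_1(i)$ from below by Chen's argument. The important point is that the constant obtained is independent of $k$.

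\begin{lmm}\label{lmm:Chen}
For $1\le i\le k$ we have $Q_1(i)\ge0.04\,\tau^2\cN X_i-o(\cN)$.
\end{lmm}

\begin{proof}
If $u<3N$ is squarefree and has no prime factor below $z$, then
\begin{equation}\label{eq:ChenIneq}
\chi_2(u)\ge1-\frac12\sum_{\substack{z\le p<y\\ p|u}}1-\frac12\beta(u).
\end{equation}
Indeed, $u$ has at most two prime factors which are at least $y$. So if $u$ has three or more prime factors, then either two of them are below $y$, or exactly one is and $\beta(u)=1$.

There are $O(N/z)$ values of $n$ for which $L_0(n)$ is divisible by the square of a prime $p\ge z$, and they contribute $o(\cN)$. Hence
\[
Q_1(i)\ge T_1-\tfrac12T_2-\tfrac12T_3-o(\cN),
\]
where
\begin{align*}
T_1&=\sum_n\chi_1(L_i(n))\rho(n)\sigma(n)\Lambda_i(n)^2,\\
T_2&=\sum_{z\le p<y}\ \sum_{n:\ p|L_0(n)}\chi_1(L_i(n))\rho(n)\sigma(n)\Lambda_i(n)^2,\\
T_3&=\sum_n\beta(L_0(n))\chi_1(L_i(n))\rho(n)\Lambda_i(n)^2 .
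\end{align*}
We write $Y=\tau^2\cN X_i$.

For $T_1$ we use $\rho\sigma\ge\rho^+\sigma^--(\rho^+-\rho^-)\sigma^+$, which is \eqref{eq:Vector}. We apply \eqref{eq:Eval2} with $\alpha=\chi_1$, $j=i$ and $G=\sigma^\pm\Lambda_i^2$. Here $\E G=X_i\,\E\sigma^\pm$, so \eqref{eq:Sigma} gives
\begin{equation}\label{eq:T1}
T_1\ge\Bigl(\frac2\theta\log(8\theta-1)-0.002\Bigr)Y-o(\cN).
\end{equation}

For $T_2$, and each $p$, we bound $\sigma(n)$ by the upper sieve of level $N^\theta/p$. This corresponds to $s=8(\theta-\log p/\log N)$, which lies in $[1,3]$. Multiplying by $\mathbf{1}(p|L_0(n))$ and summing over $p$ gives a single divisor sum of level $N^\theta$ involving only $L_0$. By Lemma \ref{lmm:LS} and Mertens' theorem, its expectation is at most
\[
\int_{1/8}^{1/3}\frac{2\tau\,dt}{t(\theta-t)}+o(1)=\frac{2\tau}{\theta}\log\frac{8\theta-1}{3\theta-1}+o(1).
\]
So \eqref{eq:Eval2} gives
\begin{equation}\label{eq:T2}
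T_2\le\Bigl(\frac2\theta\log\frac{8\theta-1}{3\theta-1}+0.002\Bigr)Y+o(\cN).
\end{equation}

For $T_3$ we switch the roles of $L_0$ and $L_i$. We bound $\chi_1(L_i(n))$ by the upper sieve of level $N^\theta$ for the primes in $[z_0,N^{\theta/2})$. This is a divisor sum involving only $L_i$, with expectation at most $2\tau/\theta+o(1)$. Since $\Lambda_i$ involves neither $L_0$ nor $L_i$, we may apply \eqref{eq:Eval2} with $\alpha=\beta$ and $j=0$, and the same factor $X_i$ appears:
\begin{equation}\label{eq:T3}
T_3\le\Bigl(\frac{2c_\beta}{\theta}+0.002\Bigr)Y+o(\cN).
\end{equation}

Combining \eqref{eq:T1}, \eqref{eq:T2} and \eqref{eq:T3}, we obtain
\[
Q_1(i)\ge\Bigl(\frac{\log\bigl((8\theta-1)(3\theta-1)\bigr)-c_\beta}{\theta}-0.004\Bigr)Y-o(\cN).
\]
We have $(8\theta-1)(3\theta-1)=1.474096$, whose logarithm exceeds $0.388$. Since $c_\beta<0.364$ and $\theta<1/2$, the coefficient of $Y$ exceeds $0.044$.
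\end{proof}

Substituting Lemma \ref{lmm:Chen} and \eqref{eq:Q2} into \eqref{eq:S}, and using Lemma \ref{lmm:Ratio}, we find that
\[
S\ge\tau\cN X\Bigl(\frac{0.04\,\eta}{3}\log k-6(m-1)\Bigr)-o(\cN).
\]
Thus $S\gg\cN$ if $k\ge e^{Cm}$ for a suitable absolute constant $C$. Every summand in \eqref{eq:S} is $O(1)$, so $\gg\cN$ summands are positive. For each of these $n$, at least $m$ of $L_1(n),\dots,L_k(n)$ are prime, $L_0(n)$ has at most two prime factors, and $\rho(n)=1$.

It remains to check (3). After discarding $O(N/z_0)$ values of $n$, we may assume that every $L_j(n)$ is squarefree. Suppose that $j>k$ and that $L_j(n)$ has at least $2v/\eta$ prime factors. All of them are at least $z_1$, and the product of the $v$ smallest is at most $(3N)^{\eta/2}\le R$. This contradicts $\Psi(n)=0$. Hence $L_j(n)$ has fewer than $2v/\eta$ prime factors, which is at most $C\log(2\ell)$ for an absolute constant $C$. This proves Theorem \ref{thrm:Main}.

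\section{Proof of Theorem \ref{thrm:Goldbach}}
Let $M$ be the integer to be represented. Take $\ell=0$ and $k=\lceil e^{Cm}\rceil$, with $C$ as in Theorem \ref{thrm:Main}. Let $q_1,\dots,q_k$ be the first $k$ primes exceeding $k+1$.

By Lemma \ref{lmm:FL} with $\kappa=1$ and $s$ a large absolute constant, there is an absolute constant $A$ such that every interval of length $k^A$ contains an integer with no prime factor up to $k+1$. Choose $0\le b\le k^A$ so that $M+b$ is such an integer, and put
\[
N=M/3,\qquad L_0(n)=M-n,\qquad L_i(n)=n+b+q_i\quad(1\le i\le k).
\]
If $p\le k+1$ then none of these forms vanishes at $n\equiv-b\pmod p$. If $p>k+1$ then $\nu(p)\le k+1<p$. So (a) holds, and (b) and (c) hold with constants depending only on $k$.

The argument of the previous section now gives, for all large $M$, an integer $n\in(M/3,2M/3]$ such that $q=M-n$ has at most two prime factors and at least $m$ of the numbers $n+b+q_i$ are prime. Since $b+q_k\le e^{O(m)}$ with an absolute implied constant, this proves Theorem \ref{thrm:Goldbach}.

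\end{document}
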